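\documentclass[12pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Rm}{\mathrm{R}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{R-matrix and Selberg integrals for simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
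\maketitle

\begin{abstract}
Let $\g$ be a complex simple Lie algebra and $\nu$ a weight of multiplicity one in a finite-dimensional or generalized Verma $\g$-module. We evaluate the corresponding Selberg integral, over an explicit chain, as an explicit product of $\Gamma$-functions. This proves the conjecture of Mukhin and Varchenko for a generic first highest weight, in all Lie types.
\end{abstract}

\section{Introduction}
Selberg's multiple beta integral \cite{Sel} is the simplest of the hypergeometric integrals that solve the Knizhnik--Zamolodchikov equations \cite{SV}. For a simple Lie algebra $\g$, two weights $\Lambda,\mu$, and simple roots $\al_{j_1},\ldots,\al_{j_N}$ with sum $\bt$, its integrand generalizes to a power $\Phi^\gm$ of the master function
$$
\Phi(t)=\prod_{a=1}^N |t_a|^{-(\Lambda,\al_{j_a})}|1-t_a|^{-(\mu,\al_{j_a})}\prod_{a<b}|t_a-t_b|^{(\al_{j_a},\al_{j_b})}.
$$
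Mukhin and Varchenko \cite{MV} conjectured that $\int\Phi^\gm dt$, taken over a suitable domain, is a product of $\Gamma$-functions whenever the singular vectors of weight $\Lambda+\mu-\bt$ in the tensor product of the modules with highest weights $\Lambda$ and $\mu$ form a line. The conjecture specifies neither the domain nor the product; see the survey \cite{FW}.

For $\mu$ proportional to the first fundamental weight, the integral was evaluated by Tarasov and Varchenko for $\mathfrak{sl}(3)$, \cite{TV2}, and by Warnaar for all $\mathfrak{sl}(n)$, \cite{W}. Mimachi and Takamuki \cite{MT} treated the vector representations of types $B$, $C$, $D$. Gamma products for determinants of hypergeometric solutions are predicted by the dynamical difference equations of \cite{TV1}, which were verified for $\mathfrak{sl}(n)$ in \cite{MaV}. For minuscule $\mu$ there are related hook formulas and $q$-series \cite{Nak,KY,DS}. As far as we know, no evaluation for general $\g$ and $\mu$ has been given.

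We solve the problem for generic $\Lambda$, that is, with all exponents at $t_a=0$ left free, as in Selberg's formula. Let $V$ be the finite-dimensional irreducible module, or more generally a generalized Verma module, of highest weight $\mu$, and put $\nu=\mu-\bt$. For generic $\Lambda$, the hypothesis of the conjecture says that $\dim V[\nu]=1$. Theorem \ref{main} then gives
\begin{equation}
\label{intro}
\int\Phi^\gm dt=c_\nu\prod_{\al>0}\prod_{m=1}^{p_\al}
\frac{\Gamma\bigl((A-\gm\rho,\al)+m\gm d_\al\bigr)}{\Gamma\bigl(1+(A-\gm\rho-\gm\nu,\al)-m\gm d_\al\bigr)}.
\end{equation}
Here $(A,\al_j)=1-\gm(\Lambda,\al_j)$, $d_\al=\frac12(\al,\al)$, and $p_\al$ is the largest $m$ such that $\nu+m\al$ is a weight of $V$. The constant $c_\nu$ is the product of $\Gamma$-functions (\ref{const}). The chain of integration is a combination of simplices whose coefficients are matrix elements of the quantized module $V$. The formula also holds at special $\Lambda$. We do not treat the degenerate situation in which the singular vectors form a line only because $\Lambda$ is special, while $\dim V[\nu]>1$.

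Our main tool is taken from Ashton and Mudrov \cite{AM}. They replaced root vectors by the entries of the R-matrix with one leg in the natural representation, and wrote lowering operators as sums over routes of products of these entries, with one Cartan denominator at each node. The construction extends to other modules \cite{Mud} and is a form of the equation of \cite{ABRR}. We apply it to contours of integration. It is known that nested loops model a quantum Verma module, and that collapsing them onto a segment computes the Shapovalov form \cite{BMP,FeW,Var}. So a lowering operator converts our chain into a combination of loops, over which the integrals are entire in $A$, and the denominators of the routes locate the poles of the Selberg integral. A reversal symmetry of the lowering operator locates its zeros. Liouville's theorem then yields (\ref{intro}).

\subsection{Quantized universal enveloping algebra}
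Let $\g$ be a complex simple Lie algebra with Cartan subalgebra $\h$, root system $\Rm$, positive roots $\Rm^+$ and simple roots $\al_1,\ldots,\al_n$. The inner product on $\h^*$ is normalized by $d_\al=1$ for short roots. We write $d_j=d_{\al_j}$ and $\al^\vee=\al/d_\al$. The half-sums of the positive roots and coroots are $\rho$ and $\rho^\vee$. The monoid generated by $\Rm^+$ is $Q_+$, and $\hgt\ka=(\ka,\rho^\vee)$.

Put $q^z=e^{\pi\ii\gm z}$ and $[z]_j=\sin(\pi\gm d_jz)/\sin(\pi\gm d_j)$. Until the last step of the proof of Theorem \ref{main}, $\gm$ is real and $q$ is transcendental; in particular, $\gm$ is irrational. The algebra $U_q(\g)$ has the usual generators $e_j,f_j,K_j^{\pm1}$, with
$$
[e_j,f_k]=\dt_{jk}\frac{K_j-K_j^{-1}}{q^{d_j}-q^{-d_j}}.
$$
Let $U^+$ and $U^-$ be the subalgebras generated by the $e_j$ and by the $f_j$, and let $U^\pm_\ka$ be their components of weight $\pm\ka$. The $q$-Serre relations have real coefficients. They admit an isomorphism $\omega\colon U^+\to U^-$, $e_j\mapsto f_j$, and an anti-automorphism $\si$ of $U^-$ fixing each $f_j$.

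A word $\vec j=(j_1,\ldots,j_N)$ in the letters $1,\ldots,n$ has weight $\sum_a\al_{j_a}$. We set $f_{\vec j}=f_{j_1}\cdots f_{j_N}$. Let $M_\la$ be the Verma module with generator $1_\la$. We identify its weight space $M_\la[\la-\ka]$ with $U^-_\ka$. Then
\begin{equation}
\label{action}
e_kf_{\vec j}1_\la=\sum_{a:\,j_a=k}\bigl[(\la,\al_k^\vee)-s_a\bigr]_k\,f_{\vec j\setminus a}1_\la,
\qquad s_a=\sum_{b>a}(\al_{j_b},\al_k^\vee),
\end{equation}
where $\vec j\setminus a$ is $\vec j$ with the $a$-th letter deleted. For $y\in M_\la[\la-\ka]$ and a word $\vec j$ of weight $\ka$, define a number $\langle\vec j,y\rangle$ by $e_{j_N}\cdots e_{j_1}y=\langle\vec j,y\rangle1_\la$. By the determinant formula of De Concini and Kac \cite{DCK}, the resulting pairing of $U^+_\ka$ with $M_\la[\la-\ka]$ is non-degenerate unless
\begin{equation}
\label{KK}
q^{2(\la+\rho,\al)-2md_\al}=1\quad\mbox{for some }\al\in\Rm^+,\ m\geqslant1.
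\end{equation}

Fix a subset $J\subset\{1,\ldots,n\}$ and a weight $\mu$ such that $\mu_j=(\mu,\al_j^\vee)$ is a non-negative integer for $j\in J$. The other $\mu_j$ are arbitrary; we keep them real until the last step of the proof. Put
$$
V=M_\mu\Big/\sum_{j\in J}U^-f_j^{\mu_j+1}1_\mu
$$
and denote its generator by $v_\mu$. If $J$ contains all indices, then $V$ is the finite-dimensional irreducible module, and it has the classical character \cite[Ch.~5]{Jan}. In general $V$ is a generalized Verma module.

\section{Weights of multiplicity one}
Throughout the paper, $\nu=\mu-\bt$ is a weight with $\dim V[\nu]=1$, and $N=\hgt\bt$. Such weights of finite-dimensional modules are classified in \cite{BZ}, but we do not need the list. For $\al\in\Rm^+$ put
$$
p_\al=p_\al(\nu)=\max\{m:V[\nu+m\al]\neq0\},\qquad
\dt_\al(\nu)=p_\al\bigl(1-\gm(\nu,\al)-\gm d_\al(p_\al+1)\bigr).
$$

As a $U^-$-module, $V$ does not depend on the $\mu_j$ with $j\notin J$. If these are large integers, then $V$ agrees with the finite-dimensional module in all weights from $\nu+Q_+$. For fixed $\bt$, the identities of this section are affine in these $\mu_j$. We may therefore assume in the proofs that $V$ is finite-dimensional. Where only its character matters, we regard it as a classical $\g$-module.

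\begin{lemma}
\label{strings}
Let $\al\in\Rm^+$. The line $V[\nu]$ lies in an irreducible module of highest weight $(\nu,\al^\vee)+2p_\al$ over the subalgebra $\mathfrak{sl}(2)$ of $\al$, and $\dim V[\nu+p_\al\al]=1$. If $\al=\al_k$, then $f_k^{p_\al}$ maps $V[\nu+p_\al\al]$ onto $V[\nu]$.
\end{lemma}
\begin{proof}
Exactly one irreducible summand of the $\mathfrak{sl}(2)$-module $\bigoplus_mV[\nu+m\al]$ contains the weight $\nu$. It is therefore strictly longer than all the others. For simple $\al$, the same argument applies to $U_q(\mathfrak{sl}(2))$.
\end{proof}

If $\nu\neq\mu$, then $p_{\al_k}>0$ for some $k$. So we can choose weights $\mu=\nu_0,\nu_1,\ldots,\nu_R=\nu$ of multiplicity one and indices $k_1,\ldots,k_R$ with
$$
\nu_{r-1}=\nu_r+p_r\al_{k_r},\qquad p_r=p_{\al_{k_r}}(\nu_r)>0.
$$
The vector $v_\nu=f_{k_R}^{(p_R)}\cdots f_{k_1}^{(p_1)}v_\mu$, where $f_k^{(p)}=f_k^p/[p]_k!$, spans $V[\nu]$. For words of weight $\bt$, define real numbers $\varphi_\nu(\vec j)$, which are rational functions of $q$, by
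\begin{equation}
\label{phi}
f_{j_N}\cdots f_{j_1}v_\mu=\varphi_\nu(\vec j)\,v_\nu.
\end{equation}
With the same data we associate the constant
\begin{equation}
\label{const}
c_\nu=\prod_{r=1}^Rc\bigl(\gm d_{k_r};(\nu_{r-1},\al_{k_r}^\vee),p_r\bigr),\qquad
c(g;l,p)=\prod_{m=1}^p\frac{\Gamma(1-g)\,\Gamma\bigl(1-(l+1-m)g\bigr)}{\Gamma(1-mg)}.
\end{equation}

\begin{lemma}
\label{count}
One has $\sum_{\al\in\Rm^+}p_\al=N$ and $\sum_{\al\in\Rm^+}\dt_\al(\nu)=\Delta$, where
$$
\Delta=(\mu-\nu,\rho^\vee)+\frac\gm2\bigl(\|\nu+\rho\|^2-\|\mu+\rho\|^2\bigr).
$$
The same holds for a finite-dimensional irreducible module over any reductive Lie algebra.
\end{lemma}
\begin{proof}
Suppose first that $\nu$ is dominant. Lusztig's $t$-analogue of the weight multiplicity is the coefficient $\mathrm m(t)$ of $e^\nu$ in
$$
\mathrm{ch}\,V\prod_{\al>0}\frac{1-e^{-\al}}{1-te^{-\al}}.
$$
By the Weyl character formula, it is a monic polynomial of degree $N$. Its coefficients are non-negative \cite{Lus1,Kato} and $\mathrm m(1)=1$. Hence $\mathrm m(t)=t^N$. Differentiation at $t=1$, cf.\ \cite{Pan}, gives
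$$
N=\sum_{\al>0}\sum_{m\geqslant1}\dim V[\nu+m\al].
$$
Since $\nu$ is dominant, these dimensions are at most $1$, and the sum equals $\sum p_\al$.

For arbitrary $\nu$, define $p_\al$ for all roots by the same rule, so that $p_{-\al}=p_\al+(\nu,\al^\vee)$. Then $\sum_{\al>0}p_\al+(\nu,\rho^\vee)=\frac12\sum_{\al\in\Rm}p_\al$ depends only on the Weyl group orbit of $\nu$. It equals $(\mu,\rho^\vee)$ by the dominant case. This proves the first identity.

Let $e_\al,f_\al$ be the nilpotent elements of a standard $\mathfrak{sl}(2)$-triple. By Lemma \ref{strings}, $f_\al e_\al$ acts on $V[\nu]$ by $p_\al\bigl((\nu,\al^\vee)+p_\al+1\bigr)$. Evaluating the Casimir element on $V[\nu]$, we get
$$
\|\mu+\rho\|^2=\|\nu+\rho\|^2+2\sum_{\al>0}p_\al\bigl((\nu,\al)+d_\al(p_\al+1)\bigr).
$$
This gives the second identity. The argument did not use simplicity of $\g$.
\end{proof}

\begin{lemma}
\label{wall}
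Let $\nu'=\nu+p\al_k$ with $p=p_{\al_k}(\nu)$. Suppose that $(\xi,\al_k)=0$ and $(\xi,\al_j)>0$ for $j\neq k$. Then
$$
\sum_{\al\in\Rm^+\setminus\{\al_k\}}\bigl(\dt_\al(\nu)-\dt_\al(\nu')\bigr)\log(\xi,\al)=0.
$$
\end{lemma}
\begin{proof}
Let $\Psi\subset\Rm$ be a closed symmetric subsystem containing $\al_k$. Then $\al_k$ is a simple root of $\Psi^+=\Psi\cap\Rm^+$. Let $\mathfrak r\supset\h$ be the reductive subalgebra with roots $\Psi$. The line $V[\nu]$ generates an irreducible $\mathfrak r$-module. By Lemma \ref{strings}, this module contains $V[\nu']$ and has the same numbers $p_\al(\nu)$, $p_\al(\nu')$, $\al\in\Psi^+$, as $V$. Apply Lemma \ref{count} to both of its weights $\nu$ and $\nu'$. Since $(\rho_{\mathfrak r},\al_k^\vee)=(\al_k,\rho_{\mathfrak r}^\vee)=1$, we obtain
$$
\sum_{\al\in\Psi^+}\bigl(\dt_\al(\nu)-\dt_\al(\nu')\bigr)
=p+\frac\gm2\bigl(\|\nu+\rho_{\mathfrak r}\|^2-\|\nu'+\rho_{\mathfrak r}\|^2\bigr)=\dt_{\al_k}(\nu).
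$$
As $\dt_{\al_k}(\nu')=0$, the sum over $\Psi^+\setminus\{\al_k\}$ vanishes.

Now group the positive roots $\al\neq\al_k$ according to the plane spanned by $\al$ and $\al_k$. The roots in such a plane form a system with a basis $\al_k,\al'$. If $l_\al\in\{1,2,3\}$ is the coefficient of $\al'$ in $\al$, then $\log(\xi,\al)=\log(\xi,\al')+\log l_\al$. For $l=1,2,3$, take for $\Psi$ the roots in the plane whose coefficient of $\al'$ is divisible by $l$. The three resulting identities say that the contributions of $\log(\xi,\al')$, $\log2$ and $\log3$ from this plane are zero.
\end{proof}

\section{R-matrix and lowering operators}
We use the variable $A=-\gm\la\in\h^*$ in place of $\la$. Put
$$
\ell_\ka(A)=(A-\gm\rho,\ka)+\frac\gm2(\ka,\ka),\qquad x_{\al,m}(A)=(A-\gm\rho,\al)+m\gm d_\al.
$$
Then $\ell_{m\al}=mx_{\al,m}$, and condition (\ref{KK}) reads $x_{\al,m}(A)\in\Z$. By a trigonometric polynomial or a rational function of $A$ we mean a Laurent polynomial or a rational function in the variables $e^{\pi\ii(A,\al_j)}$.

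\subsection{Sum over routes}
Suppose that $\la$ does not satisfy (\ref{KK}). For $v\in V[\nu+\ka]$, $\ka\in Q_+$, there is a unique $y(v)\in M_\la[\la-\ka]$ with the following property: for $u\in U^+_\ka$, the coefficient of $1_\la$ in $u\,y(v)$ equals the coefficient of $v_\nu$ in $\omega(u)v$. Put $y(v)=0$ on the other weight spaces. Then
$$
y(v_\nu)=1_\la,\qquad u\,y(v)=y\bigl(\omega(u)v\bigr)\quad\mbox{for all }u\in U^+.
$$
Our lowering operator is $y(v_\mu)$. We regard it as a rational function $y(A)$ with values in $U^-_\bt$. It is characterized by
\begin{equation}
\label{dual}
\langle\vec j,y(A)1_\la\rangle=\varphi_\nu(\vec j).
\end{equation}

Let $\Theta=1\otimes1+\sum_su^-_s\otimes u^+_s$ be the quasi-R-matrix, with homogeneous $u_s^\pm\in U^\pm$ of opposite non-zero weights, and let $S$ be the antipode. The operator $\Omega=1+\sum_sS(u_s^-)u_s^+$ satisfies $\Omega f_j=f_jK_j\Omega K_j$, \cite[\S6.1]{Lus2}. Consequently it acts on $M_\la[\la-\ka]$ by the scalar $q^{2(\la+\rho,\ka)-(\ka,\ka)}=e^{-2\pi\ii\ell_\ka(A)}$.

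Choose a weight basis $v_0=v_\nu,v_1,\ldots,v_L=v_\mu$ of $\bigoplus_{\ka\in Q_+}V[\nu+\ka]$, and let $\nu+\ka_l$ be the weight of $v_l$. The entries of the R-matrix with one leg in $V$ are
$$
f_{lm}=\sum_s\bigl(\mbox{coefficient of }v_m\mbox{ in }\omega(u_s^+)v_l\bigr)\,S(u_s^-).
$$
A route is a sequence $(m_0,\ldots,m_r)$ with $m_0=L$, $m_r=0$ and $\ka_{m_{a-1}}-\ka_{m_a}\in Q_+\setminus\{0\}$ for all $a$. The following is the analogue for $V$ of the lowering operator formula of \cite{AM}, cf.\ \cite{Mud}.

\begin{lemma}
\label{routes}
For generic $A$,
$$
y(A)1_\la=\sum_{\mathrm{routes}}f_{m_0m_1}\cdots f_{m_{r-1}m_r}1_\la\,\prod_{a=0}^{r-1}\frac{1}{e^{-2\pi\ii\ell_{\ka_{m_a}}(A)}-1}.
$$
\end{lemma}
\begin{proof}
Applying $\Omega$ to $y(v_l)$ gives $\bigl(e^{-2\pi\ii\ell_{\ka_l}}-1\bigr)y(v_l)=\sum_mf_{lm}\,y(v_m)$. Iterate this relation, starting from $l=L$.
\end{proof}

Let $\Pc$ be the set of pairs $(\al,m)$ with $\al\in\Rm^+$ and $1\leqslant m\leqslant p_\al$. It has $N$ elements by Lemma \ref{count}.

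\begin{propn}
\label{poles}
There is a subset $\Pc_0\subset\Pc$ such that, for
$$
D(A)=\prod_{(\al,m)\in\Pc_0}\sin\pi x_{\al,m}(A),
$$
the function $Y(A)=D(A)y(A)$ is a trigonometric polynomial that does not vanish on any hypersurface.
\end{propn}
\begin{proof}
By (\ref{KK}), the poles of $y$ lie on hyperplanes $H=\{x_{\al,m}=l\}$, $l\in\Z$. The numerators in Lemma \ref{routes} are entire in $A$. Suppose that the denominator $e^{-2\pi\ii\ell_\ka}-1$ vanishes on $H$. Then $\ka$ is proportional to $\al$. As $\al$ is primitive in the root lattice, $\ka=m'\al$ with an integer $m'\geqslant1$. On $H$ we have $\ell_\ka=m'\bigl(l+(m'-m)\gm d_\al\bigr)$, which is an integer only for $m'=m$. A route passes through the weight $\nu+m\al$ at most once, and only if $m\leqslant p_\al$. So the pole along $H$ is at most simple, and it is absent unless $(\al,m)\in\Pc$.

By (\ref{action}), a shift of $A$ by a fundamental coweight changes $y$ at most by a sign. Since $\al$ is primitive, the presence of a pole on $H$ does not depend on $l$. Let $\Pc_0$ consist of the pairs for which it is present. Then $Y$ is rational and entire, hence a trigonometric polynomial. If $Y$ vanished on an irreducible hypersurface, then so would $D$, by (\ref{dual}). But $y$ has a pole along every component of $\{D=0\}$, and the zeros of $D$ are simple.
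\end{proof}

\subsection{Reversal symmetry}
Introduce the involution
$$
\la^*=-\la-2\rho-\nu,\qquad A^*=-A+\gm(2\rho+\nu).
$$

\begin{lemma}
\label{reverse}
Let $k\in J$, $M=\mu_k+1$ and $u\in U^-_\bt$. If $e_k^Mu1_\la=u'1_\la$ with $u'\in U^-$, then $e_k^M\si(u)1_{\la^*}=(-1)^M\si(u')1_{\la^*}$.
\end{lemma}
\begin{proof}
Take $u=f_{\vec j}$ and put $z=(\la,\al_k^\vee)$. Fix positions $a_1<\ldots<a_M$ occupied by the letter $k$. According to (\ref{action}), deletion of $a_r$ produces the factor $[z-s_{a_r}+2i_r]_k$. Here $s_{a_r}$ is computed in the original word, and $i_r$ is the number of the positions $a_{r+1},\ldots,a_M$ deleted earlier. The orders of deletion correspond bijectively to the sequences $(i_r)$ with $0\leqslant i_r\leqslant M-r$. Since $\sum_{i=0}^l[w+2i]_k=[l+1]_k[w+l]_k$, the total coefficient is
$$
[M]_k!\prod_{r=1}^M[z-s_{a_r}+M-r]_k.
$$
For the reversed word and the weight $\la^*$, we must replace $z$ by $-z-2-(\nu,\al_k^\vee)$, $s_a$ by $(\bt,\al_k^\vee)-2-s_a$, and $M-r$ by $r-1$. As $(\nu+\bt,\al_k^\vee)=M-1$, each of the $M$ factors changes sign.
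\end{proof}

\begin{propn}
\label{symmetry}
$\si\bigl(Y(A^*)\bigr)$ is a non-zero constant multiple of $Y(A)$.
\end{propn}
\begin{proof}
For generic $\la$, the vectors in $M_\la[\la-\bt]$ killed by all $e_k^{\mu_k+1}$, $k\in J$, form the dual space of the weight $\bt$ component of $U^+/\sum_{k\in J}U^+e_k^{\mu_k+1}$. This component is isomorphic to $V[\nu]$. So these vectors form a line, which is spanned by $Y(A)1_\la$. By Lemma \ref{reverse}, $\si\bigl(Y(A^*)\bigr)=w(A)Y(A)$ with a rational function $w$.

By Proposition \ref{poles}, $w$ has neither zeros nor poles. Thus $w$ is a constant times a monomial in the $e^{\pi\ii(A,\al_j)}$. For real $A$, both $Y(A)$ and $Y(A^*)$ lie in the real span of the $f_{\vec j}$, because the coefficients in (\ref{action}) and (\ref{dual}) are real. That span is a real form of $U^-_\bt$. So $w$ is real for real $A$, and the monomial is trivial.
\end{proof}

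\section{Selberg integrals}
For a word $\vec j$ of weight $\bt$, put $g_{0b}=-\gm(\mu,\al_{j_b})$ and $g_{ab}=\gm(\al_{j_a},\al_{j_b})$ for $1\leqslant a<b\leqslant N$. Define
$$
I_{\vec j}(A)=\int\limits_{1>t_1>\ldots>t_N>0}\ \prod_{a=1}^Nt_a^{(A,\al_{j_a})-1}(1-t_a)^{g_{0a}}\prod_{1\leqslant a<b\leqslant N}(t_a-t_b)^{g_{ab}}\,dt,
$$
\begin{equation}
\label{chain}
I_\nu(A)=\sum_{\vec j}\varphi_\nu(\vec j)\,I_{\vec j}(A).
\end{equation}
Up to a renumbering of the variables, all $I_{\vec j}$ have the same integrand $\Phi^\gm$. So $I_\nu$ is the integral of $\Phi^\gm$ over a chain in $[0,1]^N$.

Fix $\epsilon>0$ with $\epsilon\hgt\al<\frac12$ for all $\al\in\Rm^+$. Let $\Dc$ be the domain where $\re(A,\al_j)>\epsilon$ for all $j$. From now on we assume that $\gm<0$ and that $|\gm|$ is sufficiently small in terms of $\mu$ and $\bt$.

\subsection{Integrals over simplices}
Let $\bt_a=\sum_{b\geqslant a}\al_{j_b}$ be the weights of the tails of $\vec j$. The substitution $t_a=z_1\cdots z_a$ gives
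\begin{equation}
\label{cube}
I_{\vec j}(A)=\int_{(0,1)^N}\prod_{a=1}^Nz_a^{\ell_{\bt_a}(A)-1}\,H(z)\,dz,\qquad
H(z)=\prod_{0\leqslant a<b\leqslant N}(1-z_{a+1}\cdots z_b)^{g_{ab}}.
\end{equation}

\begin{lemma}
\label{bounds}
The integral $I_{\vec j}$ converges and is holomorphic in the convex domain where $\re\ell_{\bt_a}>0$ for all $a$. This domain contains $\Dc$, and $I_{\vec j}$ is bounded on $\Dc$. If $(\xi,\al_j)>0$ for all $j$, then $I_{\vec j}(A+s\xi)=O(s^{-\Delta})$ as $s\to+\infty$.
\end{lemma}
\begin{proof}
Since $1-z_b\leqslant1-z_{a+1}\cdots z_b\leqslant1$ and $\gm$ is small,
\begin{equation}
\label{dom}
H(z)\leqslant\prod_b(1-z_b)^{-1/2}.
\end{equation}
Also $\re\ell_{\bt_a}>\epsilon/2$ on $\Dc$. This proves everything except the last estimate.

Put $z_a=e^{-u_a}$. For $w>0$ and real $g$ we have $(1-e^{-w})^g\leqslant w^ge^{|g|w}$. So there is $c>0$ such that, for large $s$, the integrand with respect to $du$ is bounded by
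$$
e^{-cs\sum u_a}\prod_{a<b}(u_{a+1}+\ldots+u_b)^{g_{ab}}.
$$
This function is integrable. The product is homogeneous of degree
$\gm\bigl(\frac12(\bt,\bt)-(\mu+\rho,\bt)\bigr)=\Delta-N$. It remains to rescale $u$ by $s$.
\end{proof}

\subsection{Integrals over the torus}
Using principal branches, put
$$
K_{\vec j}(t)=\prod_{a=1}^N(-t_a)^{(A,\al_{j_a})+\sum_{b>a}g_{ab}}(1-t_a)^{g_{0a}}\prod_{1\leqslant a<b\leqslant N}(1-t_b/t_a)^{g_{ab}},
$$
$$
C_{\vec j}(A)=\int_{(-\pi,\pi)^N}K_{\vec j}\bigl(-e^{\ii\psi_1},\ldots,-e^{\ii\psi_N}\bigr)\,d\psi.
$$
For $\mathfrak{sl}(2)$ this is, up to a factor, the circular form of Selberg's integral due to Morris, see \cite{FW}.

\begin{lemma}
\label{torus}
The function $C_{\vec j}$ is entire, of exponential type. If $\vec j'$ is the reversed word, then $C_{\vec j'}(A^*)=C_{\vec j}(A)$.
\end{lemma}
\begin{proof}
For $0<|\theta|<2\pi$ we have $1-e^{\ii\theta}=2|\sin\frac\theta2|\,e^{\ii(\theta-\pi\operatorname{sign}\theta)/2}$. Hence the integrand equals
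$$
\prod_ae^{\ii(X,\al_{j_a})\psi_a}\Bigl(2\cos\frac{\psi_a}2\Bigr)^{g_{0a}}
\prod_{a<b}\Bigl|2\sin\frac{\psi_a-\psi_b}2\Bigr|^{g_{ab}}e^{\frac{\pi\ii}2g_{ab}\operatorname{sign}(\psi_a-\psi_b)},
$$
where $X=A-\gm(\rho+\frac12\nu)=\frac12(A-A^*)$. For small $\gm$ it is integrable, which gives the first statement. The second follows by the substitution $\psi_a\mapsto-\psi_{N+1-a}$.
\end{proof}

The next lemma is a version of the relation between contours and the Shapovalov form found in \cite{BMP,FeW,Var}.

\begin{lemma}
\label{collapse}
Let $b_\bt=\prod_a(-2\sin\pi\gm d_{j_a})$. For $A\in\Dc$,
$$
C_{\vec j}(A)=b_\bt\sum_{\vec k}\langle\vec k,f_{\vec j}1_\la\rangle\,I_{\vec k}(A),
$$
where $\vec k$ runs over the words of weight $\bt$.
\end{lemma}
\begin{proof}
We have $d\psi_a=dt_a/(\ii t_a)$, where $t_a$ runs counterclockwise over the unit circle from $1$ to $1$. We move the variables onto the segment $[0,1]$ one at a time, in the order $t_N,t_{N-1},\ldots,t_1$. At each stage the integrand is bounded by a constant times
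$$
\prod_a|t_a|^{\epsilon-1}|1-t_a|^{g_{0a}}\prod_{a<b}|t_a-t_b|^{g_{ab}}.
$$
For small $\gm$ this is integrable, by H\"older's inequality for the finite measure $\prod_a|t_a|^{\epsilon-1}|dt_a|$. So Fubini's theorem applies.

Suppose that $t_b\in(0,1)$ for $b>a$ and $|t_b|=1$ for $b<a$, all these points being distinct and different from $1$. As a function of $t_a$, the integrand is holomorphic in the unit disc slit along $[0,1]$. It is $O(|t_a|^{\epsilon-1})$ at the origin and has finitely many other boundary singularities, all integrable. By Cauchy's theorem, the circle may be replaced by the upper side of the slit, run from $1$ to $0$, followed by the lower side, run from $0$ to $1$.

On the upper side, $-t_a$ has argument $-\pi$. For $b>a$, the number $1-t_b/t_a$ has argument $\pi$ if $t_b>t_a$, and $0$ otherwise. On the lower side all these arguments change sign. The two sides together therefore contribute the factor $2\sin\pi\theta_a$, where
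$$
\theta_a=(A,\al_{j_a})+\sum_{b>a,\ t_b<t_a}g_{ab}.
$$
After $N$ steps we obtain the integral over $(0,1)^N$ of $\prod_a2\sin\pi\theta_a$ times the integrand of $I_{\vec j}$, with $|t_a-t_b|$ in place of $t_a-t_b$.

Split the cube into simplices according to the order of the $t_a$. On each simplex,
$$
2\sin\pi\theta_a=-2\sin(\pi\gm d_{j_a})\Bigl[(\la,\al_{j_a}^\vee)-\sum_{b>a,\ t_b<t_a}(\al_{j_b},\al_{j_a}^\vee)\Bigr]_{j_a}.
$$
By (\ref{action}), the product of these $q$-numbers is the coefficient produced by deleting the letters of $\vec j$ in the order of decreasing $t_a$. The sum over the orders in which the deleted letters spell $\vec k$ is $\langle\vec k,f_{\vec j}1_\la\rangle$.
\end{proof}

\subsection{Evaluation}
The product in (\ref{intro}) is
$$
G_\nu(A)=\prod_{(\al,m)\in\Pc}\frac{\Gamma\bigl(x_{\al,m}(A)\bigr)}{\Gamma\bigl(1-x_{\al,m}(A^*)\bigr)}.
$$
We abbreviate $x=x_{\al,m}(A)$ and $x^*=x_{\al,m}(A^*)$. The sum $x+x^*=\gm(\nu,\al)+2m\gm d_\al$ does not depend on $A$, and
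\begin{equation}
\label{delta}
\sum_{m=1}^{p_\al}(1-x-x^*)=\dt_\al(\nu).
\end{equation}

\begin{propn}
\label{proportional}
On $\Dc$ one has $I_\nu(A)=\tilde c_\nu G_\nu(A)$, where $\tilde c_\nu$ does not depend on $A$.
\end{propn}
\begin{proof}
By Lemma \ref{collapse} and analyticity, the $C_{\vec j}(A)$ obey all linear relations that hold among the $f_{\vec j}$. So $f_{\vec j}\mapsto C_{\vec j}(A)$ defines a linear functional on $U^-_\bt$. Let $E(A)$ be its value on $b_\bt^{-1}Y(A)$. By Proposition \ref{poles} and Lemma \ref{torus}, $E$ is entire of exponential type. By Proposition \ref{symmetry} and Lemma \ref{torus}, $E(A^*)$ is a non-zero constant multiple of $E(A)$. By (\ref{dual}) and Lemma \ref{collapse},
$$
E(A)=D(A)I_\nu(A),\qquad A\in\Dc.
$$

Let $(\al,m)\in\Pc_0$ and let $l\geqslant1$ be an integer. By the choice of $\epsilon$, the hyperplane $x=l$ meets $\Dc$ at a multiple of $\rho^\vee$. Hence $E$ vanishes on this hyperplane, and by symmetry also on the hyperplane $x^*=l$. All these hyperplanes are distinct, because $\gm$ is small and non-zero. Therefore
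$$
Q(A)=E(A)\prod_{\Pc_0}\frac1\pi\,\Gamma(1-x)\Gamma(1-x^*)
$$
is entire. Moreover, $Q(A^*)$ is a non-zero constant multiple of $Q(A)$, and
\begin{equation}
\label{Q}
Q(A)=I_\nu(A)\prod_{\Pc_0}\frac{\Gamma(1-x^*)}{\Gamma(x)},\qquad A\in\Dc.
\end{equation}

Restrict $Q$ to a line $A_0+s\xi$, $s\in\C$, where $(\xi,\al_j)>0$ for all $j$. Take $T$ large. In the half-plane $\re s\geqslant T$, the function $Q$ grows at most polynomially, by (\ref{Q}), Lemma \ref{bounds} and Stirling's formula. The same is true for $\re s\leqslant-T$, since $(A_0+s\xi)^*=A_0^*-s\xi$. In the strip between these half-planes it grows at most exponentially, by its definition. The Phragm\'en--Lindel\"of and Liouville theorems show that $Q$ is a polynomial in $s$.

For real $s\to+\infty$, Lemma \ref{bounds} and (\ref{Q}) give $Q=O(s^{\Delta_0-\Delta})$ with $\Delta_0=\sum_{\Pc_0}(1-x-x^*)$. By (\ref{delta}) and Lemma \ref{count}, $\Delta$ is the same sum taken over $\Pc$, and all its terms are positive. If $\Pc_0\neq\Pc$, then $Q$ vanishes on every such line, and the statement holds with $\tilde c_\nu=0$. If $\Pc_0=\Pc$, then $Q$ is constant on every such line. The directions $\xi$ span $\h^*$, so $Q$ is constant.
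\end{proof}

\begin{thm}
\label{main}
Let $\g$ be any complex simple Lie algebra, $V$ a finite-dimensional irreducible or generalized Verma module, and $\nu$ a weight of $V$ of multiplicity one. Then the integral (\ref{chain}) is
$$
I_\nu(A)=c_\nu\prod_{\al\in\Rm^+}\prod_{m=1}^{p_\al}
\frac{\Gamma\bigl((A-\gm\rho,\al)+m\gm d_\al\bigr)}{\Gamma\bigl(1+(A-\gm\rho-\gm\nu,\al)-m\gm d_\al\bigr)},
$$
with $c_\nu$ given by (\ref{const}). This is an identity of meromorphic functions of $A$, $\gm$ and the $\gm\mu_j$, $j\notin J$, in the domain of absolute convergence. That domain contains all points with $A\in\Dc$ and with $\gm$ and the $\gm\mu_j$ sufficiently small.
\end{thm}
\begin{proof}
We first keep the standing assumptions on $\gm$ and $\mu$, and show that $\tilde c_\nu=c_\nu$ by induction on $R$. For $\nu=\mu$ both constants equal $1$. Otherwise put
$$
k=k_R,\quad p=p_R,\quad \nu'=\nu_{R-1},\quad g=\gm d_k<0,\quad l=(\nu',\al_k^\vee).
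$$
By Lemma \ref{bounds}, the identity of Proposition \ref{proportional} extends from $\Dc$ to the convex domain where $\re\ell_{\bt_a}>0$ for all tails of all words with $\varphi_\nu(\vec j)\neq0$. The same applies to $\nu'$.

Take $A$ real, with $(A,\al_j)$ large for $j\neq k$. Let $w=(A,\al_k)$ decrease to $w_0=-(p-1)g\geqslant0$. If a tail contains a letter other than $k$, then its exponent $\ell_{\bt_a}$ stays large. If $\varphi_\nu(\vec j)\neq0$ and $\vec j$ ends with $r$ letters $k$, then $r\leqslant p$. The exponent of this tail is $r\bigl(w+(r-1)g\bigr)$. It stays away from zero for $r<p$, and it equals $p(w-w_0)$ for $r=p$. So only the words $(\vec j',k,\ldots,k)$ with $p$ final letters $k$ contribute to the pole at $w_0$. For these words $\varphi_\nu=[p]_k!\,\varphi_{\nu'}(\vec j')$.

For such a word put $a_0=N-p+1$. By (\ref{dom}), the limit of $p(w-w_0)I_{\vec j}$ is obtained from (\ref{cube}) by setting $z_{a_0}=0$ in $H$ and dropping the integration over $z_{a_0}$. The remaining integral splits in two. The variables $z_a$ with $a>a_0$ give a positive number $Z$ that depends only on $p$ and $g$. The variables with $a<a_0$ give $I_{\vec j'}(A+\gm p\al_k)$, because
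$$
\ell_{\ka+p\al_k}(A)=\ell_\ka(A+\gm p\al_k)+\ell_{p\al_k}(A).
$$
Thus $p(w-w_0)I_\nu(A)$ tends to $[p]_k!\,Z\,I_{\nu'}(A+\gm p\al_k)$.

The same computation, with empty $\vec j'$, applies to
$$
F(w)=[p]_k!\int\limits_{1>t_1>\ldots>t_p>0}\ \prod_at_a^{w-1}(1-t_a)^{-gl}\prod_{a<b}(t_a-t_b)^{2g}\,dt.
$$
It shows that $p(w-w_0)F(w)$ tends to $[p]_k!\,Z$. Consequently
\begin{equation}
\label{limit}
\lim_{w\to w_0}\frac{I_\nu(A)}{F(w)}=I_{\nu'}(A+\gm p\al_k).
\end{equation}
Selberg's formula \cite{Sel} gives
$$
F(w)=[p]_k!\prod_{m=1}^p\frac{\Gamma\bigl(w+(m-1)g\bigr)\,\Gamma\bigl(1-(l+1-m)g\bigr)\,\Gamma(mg)}{\Gamma\bigl(1+w-(l+2-p-m)g\bigr)\,\Gamma(g)}.
$$
By the reflection formula, $[m]_k\Gamma(mg)/\Gamma(g)=\Gamma(1-g)/\Gamma(1-mg)$. Since $(\nu,\al_k^\vee)=l-2p$, we see that $F(w)$ is $c(g;l,p)$ times the product of the factors of $G_\nu$ with $\al=\al_k$. Let $G'_\nu$ be the product of the other factors. Then (\ref{limit}) and the induction hypothesis give
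$$
\tilde c_\nu\,G'_\nu(A)=c(g;l,p)\,c_{\nu'}\,G_{\nu'}(A+\gm p\al_k)\qquad\mbox{at }w=w_0.
$$
The product $G_{\nu'}$ has no factors with $\al=\al_k$. Replace $A$ by $A+s\xi$, with $\xi$ as in Lemma \ref{wall}, and let $s\to+\infty$. By (\ref{delta}) and Stirling's formula, $G'_\nu$ and $G_{\nu'}$ are asymptotic to
$$
\prod_{\al\neq\al_k}(s\xi,\al)^{-\dt_\al(\nu)}\qquad\mbox{and}\qquad\prod_{\al\neq\al_k}(s\xi,\al)^{-\dt_\al(\nu')},
$$
respectively. These two products are equal by Lemma \ref{wall}. Hence $\tilde c_\nu=c(g;l,p)\,c_{\nu'}=c_\nu$.

We have proved the formula for $A\in\Dc$, real $\mu$, and all but countably many small negative $\gm$. The bound on $|\gm|$ is locally uniform in $\mu$. The exponents of the integrand are affine in $A$, $\gm$ and the $\gm\mu_j$, $j\notin J$, so the domain of absolute convergence is convex in these variables. Both sides are meromorphic there, and the general statement follows by analytic continuation.
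\end{proof}

\subsection{Special cases}
Every extremal weight has multiplicity one. For such weights the formula reduces to a product of Euler beta functions $\mathrm B$.

\begin{corollary}
\label{extremal}
Let $\mu$ be any dominant integral weight and let $\nu$ lie in its Weyl group orbit. Then
$$
I_\nu(A)=\prod_{\al\in\Rm^+}\ \prod_{1\leqslant m\leqslant-(\nu,\al^\vee)}\mathrm B\bigl((A-\gm\rho,\al)+m\gm d_\al,\ 1-\gm d_\al\bigr).
$$
\end{corollary}
\begin{proof}
Here $p_\al=\max\{0,-(\nu,\al^\vee)\}$. So for fixed $\al$, the numbers $1-x^*$ are a permutation of the numbers $1-\gm d_\al+x$. Each $\nu_r$ is the reflection of $\nu_{r-1}$ in $\al_{k_r}$, and $c(g;p,p)=\Gamma(1-g)^p$. This reflection permutes the positive roots other than $\al_{k_r}$ and preserves their lengths. By induction on $R$, we get $c_\nu=\prod_{\al>0}\Gamma(1-\gm d_\al)^{p_\al}$.
\end{proof}

For example, take $\g$ of type $E_8$, $\mu$ the highest root and $\nu=-\mu$. Then the corollary evaluates a $58$-fold integral as a product of $58$ beta functions. If $\g$ is simply laced and $\mu$ is minuscule, then all $\varphi_\nu(\vec j)$ equal $0$ or $1$, and the chain is a region in the cube. At $\gm=0$ the corollary then becomes a coloured hook formula of the kind proved in \cite{Nak}.

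Free exponents at $t_a=1$ occur when $J$ is a proper subset. For $\g=\mathfrak{sl}(n+1)$, $J=\{2,\ldots,n\}$ and $\mu_2=\ldots=\mu_n=0$, all weights of $V$ have multiplicity one, and the integrands are those of \cite{Sel,TV2,W}. For an arbitrary $\g$, let $J$ omit one index $j$. Then all weights conjugate to $\mu-m\al_j$, $m\geqslant0$, under the Weyl group of $J$ have multiplicity one. So for each node of each Dynkin diagram, Theorem \ref{main} evaluates integrals of arbitrarily large dimension that depend on the $n+2$ continuous parameters $A$, $\gm\mu_j$ and $\gm$.

\end{document}
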